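\documentclass[12pt,a4paper]{amsart}
\usepackage{fullpage,amssymb,mathtools}
\usepackage[breaklinks]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\begin{document}
\title[The strong Artin conjecture over totally real fields]{Weight one twists and the strong Artin conjecture over totally real fields}
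\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Artin's holomorphy conjecture implies the strong Artin
conjecture for $2$-dimensional representations over every totally real
field. The proof averages a summation formula over CM quadratic orders, and
so passes from twists of finite order to twists by arbitrary Hecke
characters. Combined with the recently announced proofs of Artin holomorphy,
it gives the automorphy of icosahedral representations of every signature,
and hence Hilbert--Maass forms of eigenvalue $\frac14$ and nonsolvable type.
\end{abstract}
\maketitle

\section{Introduction}
Booker, Lee and Str\"ombergsson \cite{BLS20} classified even icosahedral
representations of small conductor by counting Maass forms of eigenvalue
$\frac14$. This works because, over $\Q$, Artin's conjecture and the converse
theorem attach such a form to each representation. Over a field with
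infinitely many units the deduction breaks down: the converse theorem asks
for twists by Hecke characters of infinite order, on which Artin's conjecture
is silent. Here we close this gap for totally real fields.

\begin{theorem}\label{thm:converse}
Let $K$ be a totally real field and
$\rho:\Gal(\overline{K}/K)\to\GL_2(\C)$ an irreducible Artin representation.
Suppose that $L(s,\rho|_M\otimes\eta)$ is entire whenever $M$ is $K$ or a
totally imaginary quadratic extension of $K$, and $\eta$ is a Hecke character
of $M$ of finite order. Then there is a cuspidal automorphic representation
of $\GL_2(\A_K)$ that corresponds to $\rho$ at every place.
\end{theorem}

\begin{theorem}\label{thm:Artin}
Assume Artin's conjecture, and let $K$ be totally real. Then every
irreducible $2$-dimensional Artin representation of $K$ is automorphic. So is
every irreducible representation of $\Gal(L/K)$ when this group is $A_5$ or
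$\SL_2(\F_5)$.
\end{theorem}

\begin{remarks}\
\begin{itemize}
\item Proofs of Artin's conjecture in full generality appear in recent
preprints of Chen \cite{Che26} and Liu \cite[Theorem~1.1]{Liu26}. They build
on work of OpenAI and follow an announcement by Alp\"oge and a collaborator;
see \cite[\S1]{Liu26} for the history. Granting that result, the conclusion
of Theorem~\ref{thm:Artin} is unconditional. We have not checked those
proofs, so we keep the conjecture as a hypothesis.
Theorem~\ref{thm:converse} is independent of them.

\item Representations with solvable image are automorphic by the work of
Langlands \cite{Lan80} and Tunnell \cite{Tun81}. Totally odd icosahedral
representations are automorphic by Khare and Wintenberger \cite{KW09} for
$K=\Q$, and by Pilloni and Stroh \cite{PS16} in general.
Theorem~\ref{thm:Artin} also covers those that are even at some or all of the
real places. The associated form has Laplace eigenvalue $\frac14$ at each
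even place, so it lies exactly at Selberg's conjectured bound.

\item For $K=\Q$, Theorem~\ref{thm:converse} is contained in the converse
theorem of Jacquet and Langlands \cite{JL70}, and Booker \cite{Boo03} showed
that the untwisted $L$-function suffices. Over number fields, Booker and
Krishnamurthy \cite{BK11} need holomorphy only for unramified twists. When
there are infinitely many units, Li and Zhang \cite{LZ26} make no assumption
on the ramified twists at all. Both results still require the unramified
characters of infinite order.

\item We use the twists of $\rho$ by weight one theta series of all CM
extensions at once. Their functional equations relate two sums of the
coefficients of $\rho$ over the values $b^2+D\ell^2$. After averaging over
$D$, the variable $b$ can be removed by Poisson summation. The main new point
is that, at a prime where the trace of Frobenius vanishes, a suitable
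congruence weight on $D$ annihilates one side of the resulting identity but
not the other.

Nonfundamental discriminants must be included for this to work. We handle
them with a local version of the relation between the Doi--Naganuma lift and
the Shimura correspondence \cite{DN69,Shi73,KZ81}. Poisson summation in a
complete family of discriminants is also the idea behind Altu\u{g}'s
treatment of the trace formula \cite{Alt15}.

\item The argument needs the units of $K$ to have finite index in those of
$M$, so it does not reach fields with a complex place. It also gives nothing
toward the Selberg eigenvalue conjecture itself, or toward showing that every
form of eigenvalue $\frac14$ comes from an Artin representation.
\end{itemize}
\end{remarks}

The paper is arranged as follows. After fixing notation in
\S\ref{ss:prelim}, we state in \S\ref{ss:poles} the restriction on poles that
drives the proof. In \S\ref{sec:summation} we prove the averaged summation
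formula for general test functions, and in \S\ref{sec:local} we construct the
test functions that we need. The theorems are deduced in \S\ref{sec:proofs}.

\subsection{Preliminaries on $L$-functions and Kirillov models}\label{ss:prelim}
Throughout, $K$ is totally real of degree $d$, with ring of integers $\OO_K$
and adele ring $\A$. We identify $K\otimes\R$ with $\R^d$, and write $\N$ for
the norm to $\Q$ or $\R$. Let $\psi=\prod_v\psi_v$ be the character of $\A/K$
with $\psi_v(x)=e^{2\pi ix}$ at the real places. We fix an irreducible
$2$-dimensional Artin representation $\rho$ of $K$, and view
$\omega=\det\rho$ as a Hecke character. The symbol $\delta_P$ is $1$ if the
statement $P$ holds and $0$ otherwise.

We write $L$ for the finite part of an $L$-function and $\Lambda$ for its
completion. The following facts are standard; see \cite{Tat79}. Let $\sigma$
be an Artin representation of a number field and $\chi$ a unitary Hecke
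character. Then $\Lambda(s,\sigma\otimes\chi)$ is a quotient of products of
Hecke $L$-functions, and it satisfies the usual functional equation. It is
holomorphic and nonzero for $\Re(s)\ge1$, except for a pole at $1-it$ when
$\sigma\otimes\chi$ contains $|\cdot|^{it}$. If it is entire then, by the
Phragm\'en--Lindel\"of principle, it is bounded in vertical strips.
Likewise, $L(s,\sigma\otimes\chi)$ has polynomial growth in vertical strips
if it is entire. Hence \cite[Theorem~12.2]{JL70} takes the following form.

\begin{lemma}[Jacquet--Langlands]\label{lem:JL}
If $\Lambda(s,\rho\otimes\chi)$ is entire for every unitary Hecke character
$\chi$ of $K$, then $\rho$ corresponds at every place to a cuspidal
automorphic representation of $\GL_2(\A)$.
\end{lemma}

Let $v$ be a finite place and put $k=K_v$. In local arguments, $\OO$ is the
ring of integers of $k$, $\p=\varpi\OO$ is its maximal ideal, and
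$q=\#\OO/\p$. Additive Haar measure gives $\OO$ volume $1$. For
$D\in k^\times$ let $M_D$ be the quadratic algebra $k\oplus k\sqrt{-D}$. We
always write its elements as $\alpha=b+\ell\sqrt{-D}$, and we set
$$
n(\alpha)=b^2+D\ell^2,\qquad\psi_D(\alpha)=\psi_v(\ell).
$$
The local Langlands correspondence \cite{Kut80} attaches to the restriction
of $\rho_v$ a tempered representation $\pi_D$ of $\GL_2(M_D)$, with central
character $\omega_v\circ n$. Let $\KK_D$ be its Kirillov model with respect
to $\psi_D$ \cite[\S2]{JL70}. This is a space of functions on $M_D^\times$
containing $C_c^\infty(M_D^\times)$, on which
\begin{equation}\label{e:Kirillov}
\bigl(\pi_D\begin{psmallmatrix}a&x\\0&1\end{psmallmatrix}W\bigr)(\alpha)
=\psi_D(x\alpha)W(a\alpha).
\end{equation}
Put $W^*=\pi_D\begin{psmallmatrix}0&1\\-1&0\end{psmallmatrix}W$. Since
$n(-1)=1$, we have $W^{**}=W$. For a character $\eta$ of $M_D^\times$, the
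integral
$$
Z(s,W,\eta)=\int_{M_D^\times}W(\alpha)\eta(\alpha)|n(\alpha)|^{s-\frac12}\,d^\times\alpha
$$
is the product of $L(s,\pi_D\otimes\eta)$ and a polynomial in $q^{\pm s}$.
It satisfies
\begin{equation}\label{e:localFE}
Z\bigl(1-s,W^*,\eta^{-1}(\omega_v\circ n)^{-1}\bigr)
=\gamma(s,\pi_D\otimes\eta,\psi_D)Z(s,W,\eta).
\end{equation}
The $L$- and $\gamma$-factors here agree with those on the Galois side.

\subsection{Poles of twists of infinite order}\label{ss:poles}
Call a prime of $K$ \emph{good} if it does not divide $6$, the different of
$K$ or the conductor of $\rho$. Our hypothesis on CM extensions is
\begin{equation}\tag{H}\label{H}
\begin{gathered}
L(s,\rho|_M\otimes\eta)\text{ is entire for every totally imaginary quadratic}\\
\text{extension }M/K\text{ and every Hecke character }\eta\text{ of }M\text{ of finite order.}
\end{gathered}
\end{equation}

\begin{theorem}\label{thm:poles}
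Assume \eqref{H}, and let $\chi$ be any unitary Hecke character of $K$. Let
$\p$ be a good prime at which $\chi$ is unramified and $\tr\rho(\Frob_\p)=0$.
Then
$$
\bigl(1-\omega\chi^2(\p)\N\p^{1-2s}\bigr)L(s,\rho\otimes\chi)
$$
is holomorphic for $0<\Re(s)<1$.
\end{theorem}

\section{Statement and proof of the summation formula}\label{sec:summation}
We assume \eqref{H} throughout this section.

\subsection{The formula for one CM field}
Let $\Gamma_\C(s)=2(2\pi)^{-s}\Gamma(s)$ and
$\gamma_\infty(s)=(\Gamma_\C(1-s)/\Gamma_\C(s))^{2d}$. For
$V\in C_c^\infty(\R_{>0})$, set
$$
\widetilde V(s)=\int_0^\infty V(y)y^{s-\frac12}\,\frac{dy}{y},\qquad
V^*(y)=\frac1{2\pi i}\int_{\Re(s)=-1}\widetilde V(s)\gamma_\infty(s)y^{s-\frac12}\,ds.
$$
Since $\gamma_\infty$ is holomorphic for $\Re(s)<1$, the function $V^*$ and
all of its derivatives decay rapidly as $y\to\infty$.

\begin{lemma}\label{lem:oneD}
Let $D\in K$ be totally positive and put $M=K(\sqrt{-D})$. For each finite
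place $v$ let $W_v\in\KK_D$ be invariant under $\OO_v^\times$. Assume that,
for almost all $v$, it is the spherical vector with $W_v(1)=1$. Put
$W=\prod_vW_v$ and $W^*=\prod_vW_v^*$. Then
$$
\sum_{\alpha\in M^\times/\OO_K^\times}W(\alpha)V\!\left(\frac{\N\alpha}{\N(4D)}\right)
=\sum_{\alpha\in M^\times/\OO_K^\times}W^*(\alpha)V^*\!\left(\frac{\N\alpha}{\N(4D)}\right).
$$
\end{lemma}
\begin{proof}
For $u\in\OO_v^\times$ we have $W_v^*(u\alpha)=\omega_v(u^2)W_v^*(\alpha)$.
Since $\omega$ is trivial on squares at the real places, $W^*$ is invariant
under $\OO_K^\times$. We may therefore choose a compact open subgroup $U$ of
the finite ideles $\A_{M,f}^\times$ that contains $\OO_K^\times$ and leaves
$W$, $W^*$ and $\omega\circ n$ invariant.

The map $M^\times/\OO_K^\times\to\A_{M,f}^\times/U$ has finite kernel,
because $\OO_K^\times$ has finite index in $\OO_M^\times$. Its cokernel $C$
is finite, and the characters of $C$ are Hecke characters of finite order.
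By orthogonality, for $\Re(s)>1$,
$$
\mathcal D(s,W):=\sum_{\alpha\in M^\times/\OO_K^\times}W(\alpha)\N\alpha^{\frac12-s}
=c\sum_{\eta\in\widehat C}\prod_{v<\infty}Z(s,W_v,\eta_v),
$$
where $c>0$ depends only on $M$, $U$ and the measures. The same formula holds
for $W^*$. Each product is $L(s,\rho|_M\otimes\eta)$ times a Dirichlet
polynomial. So, by \eqref{H}, $\mathcal D(s,W)$ is entire and of polynomial
growth in vertical strips.

The characters $\psi_D$, defined in the same way at the infinite places,
multiply to a character of $\A_M/M$. At the complex place above a real place
$v$, the representation $\rho|_M\otimes\eta$ is trivial, and $\psi_D$ is the
standard character dilated by $1/(2\sqrt{-D_v})$. The $\gamma$-factor there
is thus $(4D_v)^{1-2s}(\Gamma_\C(1-s)/\Gamma_\C(s))^2$. The map
$\eta\mapsto\eta^{-1}(\omega\circ n)^{-1}$ permutes $\widehat C$. Hence the
global functional equation and \eqref{e:localFE} give
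$$
\mathcal D(s,W)=\N(4D)^{1-2s}\gamma_\infty(s)\mathcal D(1-s,W^*).
$$
Now multiply by $\widetilde V(s)\N(4D)^{s-\frac12}$, integrate along
$\Re(s)=2$, and move the contour to $\Re(s)=-1$.
\end{proof}

\subsection{Test functions}
A \emph{test function} at a finite place $v$ is a family
$\phi=(\phi_D)_{D\in k^\times}$ of $\OO^\times$-invariant vectors
$\phi_D\in\KK_D$. We put $\phi^*=(\phi_D^*)_D$. For $n,\ell\in k^\times$ and
$b^2\ne n$ we write
\begin{equation}\label{e:coords}
\phi(n,b,\ell)=\phi_D\bigl(b+\ell\sqrt{-D}\bigr),
\qquad\text{where }D=\frac{n-b^2}{\ell^2}.
\end{equation}
We say that $\phi$ has \emph{level} $e\ge0$ if
\begin{enumerate}
\item $\phi(n,b,\ell)=0$ unless $D,b,\ell\in\p^{-e}$;
\item $|\phi(n,b,\ell)|\le q^e|\ell|^{-1}$;
\item for fixed $n$ and $\ell$, the function $b\mapsto\phi(n,b,\ell)$ extends
to a function on $k$ that is periodic modulo $\ell^3\p^e$.
\end{enumerate}
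In that case we define
$$
\phi^\natural(n,\ell)=\int_k\phi(n,b,\ell)\,db.
$$
The same notation and terminology apply to $\phi^*$.

\begin{definition}\label{def:admissible}
A product $\phi=\prod_{v<\infty}\phi_v$ of test functions is
\emph{admissible} if the following hold.
\begin{enumerate}
\item Every $\phi_v$ and every $\phi_v^*$ has a level.
\item For almost all $v$, the function $\phi_v=\phi_v^*$ has level $0$, the
vector $\phi_{v,D}$ is the normalized spherical vector when $D$ is a unit,
and $\phi_v(n,b,\ell)=\delta_{b\in\OO_v}$ when $n$ and $\ell$ are units.
\item For some $v$, all $\phi_{v,D}$ and $\phi_{v,D}^*$ vanish on the line
$\ell=0$.
\end{enumerate}
We then put $\phi^\natural=\prod_v\phi_v^\natural$.
\end{definition}

\subsection{Averaging over the discriminant}
Let $g\in C_c^\infty(\R_{>0}^d)$ and $X\ge1$. For $n\in\R_{>0}^d$ and
$\ell\in K^\times$, define
\begin{equation}\label{e:G}
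G_X(n,\ell)=\int_{\R^d}g\!\left(\frac DX\right)V\!\left(\frac{\N n}{\N(4D)}\right)db,
\qquad\text{where }D=\frac{n-b^2}{\ell^2}.
\end{equation}

\begin{proposition}\label{prop:sum}
Let $\phi$ be admissible, and suppose that $(\phi_v^*)^\natural=0$ for some
$v$. Then for every $V\in C_c^\infty(\R_{>0})$ and every $A>0$,
$$
\sum_{\ell\in K^\times/\OO_K^\times}\;\sum_{n\in K\cap\R_{>0}^d}
\phi^\natural(n,\ell)G_X(n,\ell)\ll_AX^{-A}.
$$
The estimate is uniform for $g$ in a bounded subset of
$C_c^\infty(\R_{>0}^d)$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:oneD} with $W_v=\phi_{v,D}$, multiply by $g(D/X)$, and
sum over totally positive $D\in K$. The terms with $\ell=0$ vanish on both
sides. We let $\ell$ run through representatives modulo $\OO_K^\times$, and
use $n=b^2+D\ell^2$ as a variable in place of $D$. The result is
$\Sigma(\phi,V)=\Sigma(\phi^*,V^*)$, where
$$
\Sigma(\phi,V)=\sum_\ell\sum_n\sum_{b\in K}\phi(n,b,\ell)\,
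g\!\left(\frac DX\right)V\!\left(\frac{\N n}{\N(4D)}\right).
$$
We claim that
\begin{equation}\label{e:Poisson}
\Sigma(\phi,V)=c_K\sum_\ell\sum_n\phi^\natural(n,\ell)G_X(n,\ell)+O_A(X^{-A}),
\end{equation}
with $c_K>0$ depending only on $K$. The proof will use only that $V$ is
smooth and that it decays rapidly at infinity along with its derivatives. So
it applies equally to $(\phi^*,V^*)$. In that case the main term is zero by
hypothesis, and the proposition follows.

Let $e_v$ be a level of $\phi_v$, equal to $0$ for almost all $v$, and put
$\mathfrak e=\prod_v\p_v^{e_v}$. All nonzero terms have
$b,\ell\in\mathfrak e^{-1}$ and $n\in\mathfrak e^{-3}$, and we have
$\phi(n,b,\ell)\ll|\N\ell|$. By the unit theorem we may choose the
representatives $\ell$ so that
$$
|\ell_v|\asymp|\N\ell|^{1/d}\gg1\qquad\text{for all }v\mid\infty.
$$
On the support of $g(D/X)$ we have $D_v\asymp X$, $b_v^2\le n_v$ and
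$n_v/D_v\ge\ell_v^2\gg1$.

Consider first the terms with $Y\le\max_vn_v<2Y$, where $Y\ge X^{9/8}$. There
are $Y^{O(1)}$ of them, and the argument of $V$ is $\gg Y/X\ge Y^{1/9}$.
Summing over dyadic $Y$, they contribute $O(X^{-A})$ to each side of
\eqref{e:Poisson}.

There remain $X^{O(1)}$ pairs $(n,\ell)$. They satisfy $n_v\le X^{9/8}$, and
so $|\ell_v|\ll X^{1/16}$. For each of them we apply Poisson summation to the
sum over $b\in K$. The zero frequency gives
$c_K\phi^\natural(n,\ell)G_X(n,\ell)$.

The finite part of the summand is periodic modulo $\ell^3\mathfrak e$. Its
Fourier transform is therefore supported on the frequencies $h/\ell^3$, with
$h$ in a fixed fractional ideal, and it is bounded by $X^{O(1)}$. Note that
$\|h/\ell^3\|\gg X^{-3/16}\|h\|$. The archimedean part is a function of $D/X$
with bounded derivatives of every order, and
$$
\frac{\partial(D_v/X)}{\partial b_v}=-\frac{2b_v}{\ell_v^2X}\ll X^{-7/16},
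\qquad
\frac{\partial^2(D_v/X)}{\partial b_v^2}\ll X^{-1}.
$$
Integrating by parts $B$ times bounds the term with $h\ne0$ by
$O_B\bigl(X^{O(1)}(X^{1/4}\|h\|)^{-B}\bigr)$, where the exponent $O(1)$ does
not depend on $B$. Taking $B$ large proves \eqref{e:Poisson}.
\end{proof}

\section{Local test functions}\label{sec:local}

\subsection{Good primes}\label{ss:good}
Let $v$ be good. For $D\in\OO$ let $\ve(D)=\bigl(\frac{-D}{\p}\bigr)$ be the
Legendre symbol, which is $0$ for $D\in\p$. For $n\in k^\times$ put
$$
\lambda_v(n)=\delta_{n\in\OO}\,|n|^{\frac12}\tr\Sym^{\ord n}\rho(\Frob_v).
$$
For every unramified character $\chi_v$, we then have
\begin{equation}\label{e:unram}
\int_{k^\times}\lambda_v(n)\chi_v(n)|n|^{s-\frac12}\,d^\times n=L(s,\rho_v\otimes\chi_v),
\end{equation}
where $\OO^\times$ has volume $1$. Also $|\lambda_v(n)|\le1$, since $q\ge5$.

Twisting $\rho_v$ by an unramified unitary character $\nu$ multiplies
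$\lambda_v(n)$ and all Kirillov functions by $\nu(n)$. This commutes with the
action of $\GL_2(\OO)$. In proofs we may therefore assume that $\omega_v=1$.

Suppose so, and write $(RW)(\alpha)=W(\varpi\alpha)$. Then
$(RW)^*=R^{-1}W^*$. Let $T$ be the Hecke operator of
$\begin{psmallmatrix}\varpi&0\\0&1\end{psmallmatrix}$ for the subgroup
$\GL_2(k)$ of $\GL_2(M_D)$. If $W\in\KK_D$ is fixed by $\GL_2(\OO)$ then, by
\eqref{e:Kirillov}, it is supported on $\ell\in\OO$, and
\begin{equation}\label{e:T}
TW=q\,\delta_{\ell\in\OO}RW+R^{-1}W.
\end{equation}

\begin{lemma}\label{lem:basic}
There is a test function $\phi^\circ$ of level $0$ with the following
properties. Each $\phi^\circ_D$ is fixed by $\GL_2(\OO)$, so that
$(\phi^\circ)^*=\phi^\circ$. It is the normalized spherical vector when
$\ord D\in\{0,1\}$. Moreover,
\begin{equation}\label{e:unit}
\phi^\circ(n,b,\ell)=\delta_{b\in\OO}\lambda_v(n)\qquad\text{for }\ell\in\OO^\times.
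\end{equation}
If $\omega_v=1$ and $\ell\in\p$ then, with $D$ as in \eqref{e:coords},
\begin{multline}\label{e:recursion}
\phi^\circ(n,b,\ell)=\delta_{D\in\OO}\biggl[
\phi^\circ\Bigl(n,b,\frac\ell\varpi\Bigr)
+\frac{\ve(D)}q\phi^\circ\Bigl(\frac n{\varpi^2},\frac b\varpi,\frac\ell\varpi\Bigr)\\
+\frac1q\phi^\circ\Bigl(\frac n{\varpi^4},\frac b{\varpi^2},\frac\ell\varpi\Bigr)
-\frac1q\phi^\circ\Bigl(\frac n{\varpi^4},\frac b{\varpi^2},\frac\ell{\varpi^2}\Bigr)\biggr].
\end{multline}
\end{lemma}
\begin{proof}
Assume that $\omega_v=1$, and put $\phi_D^\circ=0$ for $D\notin\OO$. Fix
$D_0$ with $\ord D_0\in\{0,1\}$, and write $\ve_0=\ve(D_0)$. The maximal
order of $M_{D_0}$ is $\OO'=\OO[\sqrt{-D_0}]$, and $\psi_{D_0}$ has conductor
$\OO'$. The normalized spherical vector in $\KK_{D_0}$ is
\begin{equation}\label{e:u0}
u_0(\alpha)=\sum_{i\ge0}\Bigl(\frac{\ve_0}q\Bigr)^i\delta_{\alpha\in\varpi^i\OO'}
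\lambda_v\bigl(n(\alpha)/\varpi^{2i}\bigr).
\end{equation}
To check this, put $a_j=\tr\Sym^j\rho(\Frob_v)$. In the split and inert
cases, \eqref{e:u0} amounts to the respective identities
$$
a_ja_{j'}=\sum_{i=0}^{\min\{j,j'\}}a_{j+j'-2i},\qquad
\tr\Sym^j\rho(\Frob_v^2)=\sum_{i=0}^j(-1)^ia_{2j-2i}.
$$
In the ramified case only the term $i=0$ is present, and the formula is
immediate.

Define polynomials in $T$ by $S_{-1}=0$, $S_0=1$ and
$S_{j+1}=q^{-1/2}TS_j-S_{j-1}$. If $W$ is fixed by $\GL_2(\OO)$ and $\ell$ is
a unit, then \eqref{e:T} and induction give
$(S_jW)(\alpha)=q^{j/2}W(\varpi^j\alpha)$ for $j\ge-1$. For $f\ge0$ set
$$
u_f=q^{-f/2}\bigl(S_f-\ve_0q^{-1/2}S_{f-1}\bigr)u_0,
$$
and put $u_{-1}=0$. These vectors are fixed by $\GL_2(\OO)$. When $\ell$ is a
unit, \eqref{e:u0} gives
\begin{equation}\label{e:ufunit}
u_f(\alpha)=u_0(\varpi^f\alpha)-\frac{\ve_0}qu_0(\varpi^{f-1}\alpha)
=\delta_{\varpi^f\alpha\in\OO'}\lambda_v\bigl(n(\varpi^f\alpha)\bigr).
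\end{equation}
The recurrence for $S_j$ gives
\begin{equation}\label{e:Tuf}
Tu_f=qu_{f+1}+\ve(\varpi^{2f}D_0)u_f+u_{f-1}\qquad\text{for }f\ge0.
\end{equation}

Now let $D=\varpi^{2f}D_0$, and identify $M_D$ with $M_{D_0}$ by
$\sqrt{-D}=\varpi^f\sqrt{-D_0}$. Then
$\psi_D(\alpha)=\psi_{D_0}(\varpi^{-f}\alpha)$, so
$W\mapsto W(\varpi^{-f}\,\cdot\,)$ is an isomorphism of representations from
$\KK_{D_0}$ to $\KK_D$. We define
$\phi^\circ_D(\alpha)=u_f(\varpi^{-f}\alpha)$. Then \eqref{e:ufunit} becomes
\eqref{e:unit}; for $D\notin\OO$, both sides of \eqref{e:unit} vanish.
Evaluating \eqref{e:Tuf} at $\varpi^{-f-1}\alpha$ and using \eqref{e:T} gives
\eqref{e:recursion}.

We verify that $\phi^\circ$ has level $0$ by induction on $j=\ord\ell$. It
vanishes for $j<0$, and the case $j=0$ is \eqref{e:unit}. For $j\ge1$,
\eqref{e:recursion} shows that $\phi^\circ$ is supported on $b\in\OO$, and
that it is bounded by $(1+3/q)q^{j-1}\le q^j$. The factors $\delta_{D\in\OO}$
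and $\ve(D)$ depend only on $b\in\OO$ modulo $\p^{2j+1}$. The four values of
$\phi^\circ$ depend only on $b$ modulo $\p^{3(j-1)+2}$. Both exponents are at
most $3j$.
\end{proof}

\subsection{A prime of trace zero}
\begin{lemma}\label{lem:tracezero}
Let $v$ be good, with $\tr\rho(\Frob_v)=0$. There is a test function $\phi$
such that $\phi$ and $\phi^*$ have levels,
$$
(\phi^*)^\natural=0,\qquad\text{and}\qquad
\phi^\natural(n,\ell)=0\quad\text{for }\ord\ell<-1.
$$
The function $F_v(n)=\phi^\natural(n,\varpi^{-1})$ is invariant under
$1+\p$. For $\chi_v$ unitary and unramified, and $\Re(s)>0$,
\begin{equation}\label{e:Mellinp}
\int_{k^\times}F_v(n)\chi_v(n)|n|^{s-\frac12}\,d^\times n
=c\,x^{-2}(1-x)(1+qx)L(s,\rho_v\otimes\chi_v),
\end{equation}
where $x=\omega_v\chi_v^2(\varpi)q^{1-2s}$ and $c$ is a nonzero constant.
\end{lemma}
\begin{proof}
Assume that $\omega_v=1$. Then $\lambda_v(n)=(-1/q)^j$ if $\ord n=2j\ge0$,
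and $\lambda_v(n)=0$ if $\ord n$ is odd. For $D\in\OO$ put
$$
r(D)=1+q\ve(D)+\frac{q^2}{q-1}\bigl(\delta_{D\in\p}-q\delta_{D\in\p^2}\bigr).
$$
This function is invariant under squares of units. We have $\int_\OO r=1$,
and $r=1-q^2$ on $\p^2$. For $n\in\OO$ and $D=n-b^2$, integration over
$b\in\OO$ gives the following values.
$$
\begin{array}{c|ccc}
&\ord n=0&\ord n=1&\ord n\ge2\\\hline
\ve(D)&-1/q&1-1/q&1-1/q\\
\delta_{D\in\p}-q\delta_{D\in\p^2}&0&1/q&1/q-1
\end{array}
$$
Hence
\begin{equation}\label{e:r}
\int_\OO r(n-b^2)\,db=\frac{q^2}{q-1}\delta_{\ord n=1}.
\end{equation}
Let $\theta_D=r(D)\phi_D^\circ$. The right-hand side of \eqref{e:r} is
supported where $\lambda_v$ vanishes, so \eqref{e:unit} shows that
\begin{equation}\label{e:thetaunit}
\theta^\natural(n,\ell)=0\qquad\text{for }\ell\in\OO^\times.
\end{equation}

We define $\phi$ by $\phi^*=\delta_{\ell\in\OO^\times}\theta$, so that
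$(\phi^*)^\natural=0$. By \eqref{e:T},
$$
\phi^*=\theta-q^{-1}R^{-1}T\theta+q^{-1}R^{-2}\theta.
$$
In particular $\phi_D^*\in\KK_D$. Since $\theta_D$ and $T\theta_D$ are fixed
by $\GL_2(\OO)$, it follows that
$$
\phi=\theta-q^{-1}RT\theta+q^{-1}R^2\theta
=(1-q^{-1})\theta+\bigl(q^{-1}-\delta_{\ell\in\p^{-1}}\bigr)R^2\theta.
$$
As $r$ is periodic modulo $\p^2$, Lemma~\ref{lem:basic} shows that $\phi$ and
$\phi^*$ have levels. We have
$(R^2\theta)^\natural(n,\ell)=q^2\theta^\natural(\varpi^4n,\varpi^2\ell)$. So
\eqref{e:thetaunit} gives $\phi^\natural(n,\ell)=0$ for $\ord\ell<-1$, while
\begin{equation}\label{e:Fp}
F_v(n)=(q-q^2)\theta^\natural(\varpi^4n,\varpi).
\end{equation}
By \eqref{e:unit} and \eqref{e:recursion}, with $n=b^2+\varpi^2D$,
$$
\theta(n,b,\varpi)=\delta_{b,D\in\OO}\,r(D)\Bigl[\lambda_v(n)
+\frac{\ve(D)}q\delta_{b\in\p}\lambda_v(n/\varpi^2)
+\frac1q\delta_{b\in\p^2}\lambda_v(n/\varpi^4)\Bigr].
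$$
This is unchanged by $(n,b)\mapsto(t^2n,tb)$ for units $t$. Hence $F_v$ is
invariant under squares of units, and in particular under $1+\p$.

It remains to compute the Mellin transform. Put $u=-qx$ and
$B=(1-u/q^2)^{-1}$, so that $B=L(s,\rho_v\otimes\chi_v)$. The function
$\Omega(n)=\lambda_v(n)\chi_v(n)|n|^{s-3/2}$ equals $u^j$ when
$\ord n=2j\ge0$, and vanishes otherwise. Thus $\int_\OO\Omega=(1-q^{-1})B$.
Changing variables from $n$ to $D$, we find that
$$
\int_k\theta^\natural(n,\varpi)\chi_v(n)|n|^{s-\frac32}\,dn=q^{-2}(J_1+J_2+J_3),
$$
where
\begin{align*}
J_1&=\int_\OO\int_\OO r(D)\Omega(b^2+\varpi^2D)\,db\,dD,\\
J_2&=-\frac uq\int_\OO\int_\OO r(D)\ve(D)\Omega(b^2+D)\,db\,dD,\\
J_3&=\frac{u^2}q\int_\OO\int_\OO r(D)\Omega(b^2+D/\varpi^2)\,db\,dD.
\end{align*}
In $J_1$ the range $b\in\p$ contributes nothing, by \eqref{e:r}. Hence
$J_1=1-q^{-1}$.

In $J_2$ the inner integral of $\Omega$ is $1$ if $\ve(D)=-1$. If
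$\ve(D)=1$, it is
$$
1-\frac2q+2\Bigl(1-\frac1q\Bigr)\sum_{j\ge1}\frac{u^j}{q^{2j}}
=2(1-q^{-1})B-1.
$$
Each of the two sets of $D$ has measure $\frac12(1-q^{-1})$, and $r\ve$ takes
the values $q-1$ and $q+1$ on them, respectively. Therefore
$$
J_2=(1-q^{-1})\Bigl[\frac uq-(q^2-1)\frac u{q^2}B\Bigr].
$$

In $J_3$ only $D\in\p^2$ contributes, and
$$
J_3=-(1-q^{-1})(q^2-1)\frac{u^2}{q^3}B.
$$
Adding the three terms, we get
$$
\frac{J_1+J_2+J_3}{1-q^{-1}}
=\Bigl(1+\frac uq\Bigr)\Bigl(1-(q^2-1)\frac u{q^2}B\Bigr)
=\Bigl(1+\frac uq\Bigr)(1-u)B.
$$
This equals $(1-x)(1+qx)B$, and \eqref{e:Mellinp} follows from \eqref{e:Fp}.
\end{proof}

\subsection{The remaining finite places}
At the other places we confine $D$ to a neighborhood of $-1$, so that $M_D$
splits.

\begin{lemma}\label{lem:bad}
Let $v$ be any finite place, $\chi_v$ a unitary character of $k^\times$,
$\ell_0\in k^\times$, and $C_v\subset k^\times$ a compact set. There is a
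function $F_v\in C_c^\infty(k^\times)$ such that
$\int F_v(n)\chi_v(n)|n|^{s-\frac12}\,d^\times n$ has no zeros with
$\Re(s)<1$, and with the following property. For each $y\in C_v$ there is a
test function $\phi$, taken from a finite set, such that
\begin{enumerate}
\item $\phi$ and $\phi^*$ have levels and vanish on the line $\ell=0$;
\item $\phi^\natural(n,\ell)=0$ for $|\ell|>|\ell_0|$;
\item $\phi^\natural(n,\ell_0)=F_v(yn)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the $\psi_v$-Kirillov model of the representation of $\GL_2(k)$
attached to $\rho_v$, and again write $*$ for the action of the Weyl element.
For $\mu=\chi_v^{\pm1}$, let $W_\mu\in C_c^\infty(k^\times)$ be the function
that transforms under $\OO^\times$ by $\mu^{-1}$ and satisfies
$$
\int_{k^\times}W_\mu(t)\mu(t)|t|^{s-\frac12}\,d^\times t
=L(1-s,\rho_v^\vee\otimes\mu^{-1})^{-1}.
$$
The right-hand side vanishes only on $\Re(s)=1$. Its product with
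$\gamma(s,\rho_v\otimes\mu,\psi_v)$ is a polynomial in $q^{\pm s}$. So, by
the local functional equation, $W_\mu^*$ also has compact support in
$k^\times$.

Let $W_1$ be the dilate of $W_{\chi_v^{-1}}$ by a power of $\varpi$ for which
the largest absolute value on the support is $|2\ell_0|$. Let
$W_2(t)=W_{\chi_v}(yt/\varpi^m)$. Fix $j$ such that $\p^j\subseteq4\p$ and
$\chi_v$ is trivial on $1+\frac12\p^j$. We take $m$ large in terms of $j$,
$C_v$ and the other data. If $D=-\xi^2$ with $\xi\in1+\p^j$, put
$$
\phi_D(\alpha)=W_1(\alpha_1)W_2(\alpha_2),\qquad\text{where }
\alpha_1=b+\ell\xi,\quad\alpha_2=b-\ell\xi.
$$
For all other $D$ put $\phi_D=0$. These functions are invariant under
$\OO^\times$, and only finitely many families $\phi$ arise as $y$ varies.
Since $\psi_D(\alpha)=\psi_v(\alpha_1/2\xi)\psi_v(-\alpha_2/2\xi)$, we have
$$
\phi_D^*(\alpha)=\omega_v(-4\xi^2)W_1^*(\alpha_1/4\xi^2)W_2^*(\alpha_2/4\xi^2).
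$$
As $m\to\infty$, the support of $W_2$ tends to $0$ and that of $W_2^*$ tends
to $\infty$. So $|\alpha_1|\ne|\alpha_2|$, and hence $\ell\ne0$, on the
supports of $\phi$ and $\phi^*$. Both are thus locally constant functions of
$(n,b,\ell)$, with compact support in the set where $Dn\ell\ne0$. This gives
(1).

We claim that
\begin{equation}\label{e:bad}
\phi(n,b,\ell)=\delta_{b\in\ell(1+\p^j)}W_1(2\ell)W_2(n/2\ell).
\end{equation}
If either side is nonzero, then $\ell$ lies in a compact subset of $k^\times$
independent of $m$, we have $|n|\ll q^{-m}$, and $b\in\ell(1+\p^j)$. For the
left-hand side this follows from $2\ell\xi=\alpha_1-\alpha_2$ and
$b=\ell\xi+\alpha_2$. Under these three conditions, $D=-\xi^2$ with
$\xi=(b/\ell)\sqrt{1-n/b^2}\in1+\p^j$. Then
$\alpha_1\in2\ell(1+\frac12\p^j)$ and $\alpha_2=n/\alpha_1$, which proves
\eqref{e:bad}. Integrating it over $b$ gives (2) and (3), with
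$$
F_v(n)=q^{-j}|\ell_0|W_1(2\ell_0)W_{\chi_v}\bigl(n/(2\ell_0\varpi^m)\bigr).
$$
Since $W_1(2\ell_0)\ne0$, the Mellin transform of $F_v$ is as claimed.
\end{proof}

\section{Artin representations}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:poles}}
Fix $s_0$ with $0<\Re(s_0)<1$. Choose a finite set $S$ of finite places, not
containing $\p$, that contains all primes that are not good and all primes
where $\chi$ ramifies. Enlarge it so that it generates the narrow ray class
group modulo $\p$. Then $\A^\times=K^\times H$, where
$$
H=\R_{>0}^d\times\prod_{v\in S}K_v^\times\times(1+\p\OO_\p)
\times\prod_{v\notin S\cup\{\p\}}\OO_v^\times.
$$
In particular there is an $\ell_0\in K^\times$ that has $\ord_\p\ell_0=-1$
and is a unit outside $S\cup\{\p\}$. We take $\varpi=\ell_0^{-1}$ as the
uniformizer at $\p$. There is also a compact set $C\subset H$ such that
$K^\times C$ contains all ideles of norm $1$. Let $C_v$ be its projection to
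$K_v^\times$.

Put $z_0=\N(\ell_0^2/4)$. Let $V\in C_c^\infty(\R_{>0})$ be nonnegative, with
$V(z_0)>0$ and support in a small neighborhood of $z_0$. Let
$g\in C_c^\infty(\R_{>0}^d)$. We define a function
$F=F_\infty\prod_{v<\infty}F_v$ on $\A^\times$ as follows.
\begin{itemize}
\item $F_\infty(n)=G_1(n,\ell_0)$ is given by \eqref{e:G} on $\R_{>0}^d$, and
is zero elsewhere. It has compact support in $\R_{>0}^d$.
\item $F_\p$ is given by Lemma~\ref{lem:tracezero}.
\item For $v\in S$, $F_v$ is given by Lemma~\ref{lem:bad}.
\item For all other $v$, $F_v=\lambda_v$.
\end{itemize}
Set $\Psi(y)=\sum_{n\in K^\times}F(ny)$. The idele norm is bounded on the
support of $F$, so $\Psi(y)=0$ when $|y|$ is large. We claim that
\begin{equation}\label{e:Psi}
\Psi(y/X)\ll_AX^{-A}\qquad\text{for }y\in C\text{ and }X\ge1,
\end{equation}
where $X$ is embedded diagonally at the real places.

Given $y\in C$, let $\phi_\p$ be the test function of
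Lemma~\ref{lem:tracezero}. For $v\in S$ let $\phi_v$ be the one attached to
$y_v$ by Lemma~\ref{lem:bad}, and elsewhere let $\phi_v=\phi_v^\circ$. The
product $\phi$ is admissible, and $(\phi_\p^*)^\natural=0$. We apply
Proposition~\ref{prop:sum} with $g(y_\infty\,\cdot\,)$ in place of $g$.

By the three local lemmas, $\phi^\natural(n,\ell)=0$ unless
$\ell\in\ell_0\OO_K$. The argument of $V$ in \eqref{e:G} is at least
$\N(\ell^2/4)$, which is at least $4z_0$ if $\ell/\ell_0\in\OO_K$ is not a
unit. So only $\ell=\ell_0$ contributes. For this term,
$$
\phi^\natural(n,\ell_0)=\prod_{v<\infty}F_v(ny_v),\qquad
G_X(n,\ell_0)=\frac{X^{d/2}}{\sqrt{\N y_\infty}}F_\infty(ny_\infty/X).
$$
This proves \eqref{e:Psi}. The bound is uniform in $y$, because only finitely
many $\phi$ occur and the functions $g(y_\infty\,\cdot\,)$ form a bounded
set.

It follows that
$$
I(s)=\int_{K^\times\backslash\A^\times}\Psi(y)\chi(y)|y|^{s-\frac12}\,d^\times y
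$$
is entire. For $\Re(s)>1$ it unfolds to the product of the local Mellin
transforms $I_v(s)$ of the functions $F_v\chi_v$. By \eqref{e:unram} and
\eqref{e:Mellinp},
\begin{equation}\label{e:I}
I(s)=c\,x^{-2}(1+qx)\,I_\infty(s)\prod_{v\in S}I_v(s)\cdot(1-x)L^S(s,\rho\otimes\chi).
\end{equation}
Here $c\ne0$, $q=\N\p$, $x=\omega\chi^2(\p)q^{1-2s}$, and $L^S$ omits the
Euler factors at $S$. The $I_v$ with $v\in S$ are entire and nonzero at
$s_0$. So is $1+qx$, since $|qx|>1$ there.

To evaluate the entire function $I_\infty$, put
$\mu_s=\chi_\infty|\cdot|^{s-1/2}$. Substitute $b=|\ell_0|\sqrt D\,t$ and
$n=D\ell_0^2(1+t^2)$ in each coordinate. This gives
$$
I_\infty(s)=|\N\ell_0|\,\mu_s(\ell_0^2)
\int_{\R_{>0}^d}g(D)\mu_s(D)\sqrt{\N D}\,d^\times D
\int_{\R^d}V\bigl(z_0\N(1+t^2)\bigr)\frac{\mu_s(1+t^2)}{\N(1+t^2)}\,dt.
$$
We choose $g$ so that the first integral is nonzero at $s_0$. If the support
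of $V$ is small enough, then $\mu_{s_0}(1+t^2)$ has positive real part
wherever the second integrand is nonzero. Hence $I_\infty(s_0)\ne0$.

By \eqref{e:I}, the function $(1-x)L^S(s,\rho\otimes\chi)$ is holomorphic at
$s_0$. The omitted Euler factors are holomorphic for $\Re(s)>0$, so the
theorem follows.\hfill$\square$

\subsection{Proof of Theorem~\ref{thm:converse}}
By Lemma~\ref{lem:JL}, it suffices to rule out a pole $s_0$ of
$\Lambda(s,\rho\otimes\chi)$ with $\chi$ unitary. Since $\rho$ is
irreducible, there are no poles with $\Re(s)\ge1$. By the functional equation
there are none with $\Re(s)\le0$. Thus $0<\Re(s_0)<1$, and $s_0$ is a pole of
$L(s,\rho\otimes\chi)$.

Let $L/K$ be the extension cut out by $\rho$. By Burnside's theorem on zeros
of irreducible characters, $\tr\rho$ vanishes on some conjugacy class
$\mathcal C$ of $\Gal(L/K)$. Put $\mu=\omega\chi^2|\cdot|^{2s_0-1}$.
Theorem~\ref{thm:poles} shows that $\mu(\p)=1$ for almost all $\p$ with
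$\Frob_\p\in\mathcal C$. In particular $\mu$ is unitary, and by the
Chebotarev density theorem
$$
\sum_{\Frob_\p\in\mathcal C}\frac{\mu(\p)}{\N\p^s}
$$
is unbounded as $s\to1^+$. Up to a bounded term, this sum is a linear
combination of the functions $\log L(s,\sigma\otimes\mu)$, where $\sigma$
runs through the irreducible representations of $\Gal(L/K)$. If $\mu$ had
infinite order then no $\sigma\otimes\mu$ would contain the trivial
character, and all of these functions would be bounded.

So $\mu$ has finite order, and hence so does
$\chi_0=\chi|\cdot|^{s_0-1/2}$. But then $L(s,\rho\otimes\chi)$ is a
translate of $L(s,\rho\otimes\chi_0)$, which is entire by the hypothesis for
$M=K$. This is a contradiction.\hfill$\square$

\subsection{Proof of Theorem~\ref{thm:Artin}}
Let $\rho$ be irreducible of dimension $2$. If it is induced from a quadratic
extension, then it is automorphic by \cite[\S12]{JL70}. Otherwise every
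$\rho|_M\otimes\eta$ in Theorem~\ref{thm:converse} is irreducible of
dimension $2$. Artin's conjecture then supplies the hypothesis of that
theorem.

The second assertion follows as in Kim \cite{Kim04}. By Tate's lifting
theorem, the projective icosahedral representation of $\Gal(L/K)$ lifts to an
Artin representation $\rho$ with values in $\C^\times\cdot\SL_2(\F_5)$.
Composing with the other $2$-dimensional representation of $\SL_2(\F_5)$,
extended by the identity on scalars, gives a second one, $\rho'$. Both are
automorphic. Every nontrivial irreducible representation of $\Gal(L/K)$ is a
twist of one of
$$
\rho,\quad\rho',\quad\Sym^2\rho,\quad\Sym^2\rho',\quad\rho\otimes\rho',\quad
\Sym^3\rho,\quad\Sym^4\rho,\quad\rho'\otimes\Sym^2\rho.
$$
These are automorphic by the functorial lifts of
\cite{GJ78,Ram00,KS02,Kim03}.\hfill$\square$

\end{document}
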